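\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{The Singer conjecture for spacelike manifolds in pseudo-hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Singer conjecture for every closed $p$-dimensional manifold whose universal cover has an equivariant spacelike immersion into a pseudo-hyperbolic space $\HH^{p,q}$. The codimension $q$ is arbitrary and no curvature condition is imposed. Consequently the conjecture holds for all $\HH^{p,q}$-convex cocompact groups with boundary $S^{p-1}$, for all closed Cauchy hypersurfaces of anti-de Sitter spacetimes, and for Gromov--Thurston branched covers of every degree. The main step is a vanishing theorem for the cohomology of a flat spinor bundle. As an application, we obtain a sharp Milnor--Wood inequality for representations of these groups into $\mathrm{SO}_0(p,q+1)$, $p$ even. In particular it applies to all even-dimensional closed hyperbolic manifolds. Equality holds on the higher higher Teichm\"uller spaces of Beyrer and Kassel.
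\end{abstract}

\tableofcontents

\section{Introduction}

The Singer conjecture predicts that the $L^2$-Betti numbers of a closed aspherical manifold $N$ of dimension $p$ satisfy
\[ b^{(2)}_j(N)=0 \qquad \mbox{for } 2j\neq p, \]
see \cite[Chapter 11]{L2}. It has been verified for locally symmetric spaces \cite{Bo}, for K\"ahler hyperbolic manifolds \cite{Gr1}, in dimension three \cite{LL}, and for four-manifolds associated with right-angled Coxeter groups \cite{DO}. Vanishing theorems under a pinching condition on the curvature go back to \cite{DX}.

A large class of aspherical manifolds arises from the pseudo-hyperbolic space $\HH^{p,q}$, the model of signature $(p,q)$ and constant negative curvature. Convex cocompact groups of isometries of $\HH^{p,q}$ are introduced in \cite{DGK1}. Those with boundary $S^{p-1}$ fill entire connected components of representation varieties \cite{Ba,BK}, which are called higher higher Teichm\"uller spaces. They act cocompactly on spacelike $p$-dimensional submanifolds \cite{SST}. Besides hyperbolic lattices, the class contains the Coxeter groups of \cite{LM} and the fundamental groups of Gromov--Thurston manifolds of cone angle larger than $2\pi$ \cite{GT,MST}.

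Apart from the cases listed above, the closest earlier result on the $L^2$-Betti numbers of these groups that we know of is due to Avramidi, Okun and Schreve \cite{AOS}. They prove the Singer conjecture for Gromov--Thurston branched covers whose degree avoids a finite set of primes, which depends on the base and the branch locus.

In Definition \ref{def:spacelike} we consider closed $p$-manifolds with an equivariant spacelike immersion of the universal cover into the quadric model of $\HH^{p,q}$. Theorem \ref{thm:singer} states that all of them satisfy the Singer conjecture. This covers every $\HH^{p,q}$-convex cocompact group with boundary $S^{p-1}$ (Corollary \ref{cor:cc}) and every closed spacelike hypersurface of an anti-de Sitter manifold (Corollary \ref{cor:ads}). For the Gromov--Thurston manifolds as defined in \cite{MST}, no restriction on the degree is needed (Corollary \ref{cor:gt}).

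The proof does not estimate ordinary harmonic forms. We work with forms taking values in the flat spinor bundle of $\R^{p,q+1}$. In the Bochner formula for this bundle, the terms that could have the wrong sign are skew-adjoint and drop out. Hence its cohomology is concentrated in the middle degree, on $N$ and on all finite covers (Theorem \ref{thm:vanishing}). For a hyperbolic manifold this is an instance of the method of Matsushima and Murakami \cite{MM}. The new point is that an arbitrary timelike second fundamental form does not affect the estimate. We then remove the coefficients by a theorem of Boschheidgen and Jaikin-Zapirain \cite{BJ}.

For $p=2$ the convex cocompact representations above are the maximal representations of surface groups into $\mathrm{SO}_0(2,q+1)$, that is, the extremal cases of a Milnor--Wood inequality \cite{BIW,CTT}. It is therefore natural to ask for such an inequality in higher dimensions. In the last section we prove it for all even $p$, with the optimal constant (Theorem \ref{thm:mw} and Corollary \ref{cor:mw}). We determine the case of equality among Anosov representations (Proposition \ref{prop:anosov}), but not among all representations.

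\section{Preliminaries}

Manifolds are smooth and connected, and $p\geq 2$. We write $\R^{p,n}$ for $\R^p\oplus\R^n$ with the quadratic form $|x|^2-|y|^2$, and $\langle\,\cdot\,,\cdot\,\rangle$ for the associated bilinear form.

\subsection{Spacelike structures}

For $q\geq0$ put
\[ Q^{p,q}=\{v\in\R^{p,q+1}\mid \langle v,v\rangle=-1\},\qquad \HH^{p,q}=Q^{p,q}/\{\pm1\}. \]

\begin{definition}\label{def:spacelike}
A {\sf spacelike structure} on a closed $p$-dimensional manifold $N$ consists of a homomorphism $\rho:\pi_1(N)\to \mathrm O(p,q+1)$, for some $q\geq 0$, and a $\rho$-equivariant immersion $f:\tilde N\to Q^{p,q}$ of the universal cover such that $g=f^*\langle\,\cdot\,,\cdot\,\rangle$ is positive definite. We call $\rho$ the {\sf holonomy}.
\end{definition}

The metric $g$ descends to $N$, and every finite cover of $N$ inherits a spacelike structure. The following lemma is well known, compare \cite{CTT,SST}.

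\begin{lemma}\label{lem:graph}
If $N$ has a spacelike structure, then $\tilde N$ is diffeomorphic to $\R^p$ and $\rho$ is injective. In particular $N$ is aspherical and $\pi_1(N)$ is residually finite.
\end{lemma}

\begin{proof}
Write points of $Q^{p,q}$ as $(x,ru)$ with $r=\sqrt{1+|x|^2}$ and $u\in S^q$. The induced metric is $h-r^2|du|^2$, where $h=|dx|^2-dr^2$ is the hyperbolic metric on $\R^p$. Thus $F=x\circ f:\tilde N\to\R^p$ satisfies $F^*h\geq g$. Since $g$ is complete, $F^*h$ is a complete Riemannian metric. So $F$ is a covering map, and hence a diffeomorphism. It follows that $f$ is injective, and therefore so is $\rho$. Finitely generated linear groups are residually finite by Malcev's theorem.
\end{proof}

Let $V=\tilde N\times_\rho\R^{p,q+1}$, with its flat connection $D$. The map $f$ defines a section $z$ of $V$ with $\langle z,z\rangle=-1$. We identify $TN$ with a subbundle of $V$ by $X\mapsto D_Xz$. This gives an orthogonal decomposition
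\begin{equation}\label{eq:split}
V=TN\oplus\R z\oplus\nu .
\end{equation}
The normal bundle $\nu$ is \emph{negative} definite, because $\dim N=p$.

Let $\nabla$ be the direct sum of the connections obtained by projecting $D$ to the three summands, and let $b(X,Y)$ be the $\nu$-component of $D_XY$. Flatness of $D$, applied to $z$, gives $D_XY-D_YX=[X,Y]$. Hence $b$ is symmetric and $\nabla$ is the Levi-Civita connection on $TN$. Moreover $\nabla z=0$.

For $v,w\in V$ put $(v\wedge w)(u)=\langle w,u\rangle v-\langle v,u\rangle w$. In a local orthonormal frame $e_1,\dots,e_p$ of $TN$ we have
\begin{equation}\label{eq:gauss}
D_X=\nabla_X+z\wedge X+\sum_l b(X,e_l)\wedge e_l .
\end{equation}
Indeed, both $D_X-\nabla_X$ and the sum of the last two terms are skew-symmetric and interchange $TN$ and $\R z\oplus\nu$. Both send $Y\in TN$ to $g(X,Y)z+b(X,Y)$, so they coincide.

\subsection{Flat spinor bundles}\label{sec:spin}

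We use the Clifford algebra of $\R^{p,n}$ with the relation $vw+wv=2\langle v,w\rangle$. The identity component $\mathrm{Spin}_0(p,n)$ of the spin group is a linear group, and it covers $\mathrm{SO}_0(p,n)$ with kernel $\{\pm1\}$. For orthogonal vectors $v,w$, the element $v\wedge w\in\mathfrak{so}(p,n)$ corresponds to $\frac12vw$.

\begin{lemma}\label{lem:lift}
Let $\Gamma$ be finitely generated. Any homomorphism $\rho:\Gamma\to\mathrm O(p,n)$ lifts to $\mathrm{Spin}_0(p,n)$ on a subgroup of finite index.
\end{lemma}

\begin{proof}
We may assume that $\rho(\Gamma)\subset\mathrm{SO}_0(p,n)$. The preimage of $\rho(\Gamma)$ in $\mathrm{Spin}_0(p,n)$ is a finitely generated linear group. By Selberg's lemma it has a torsion-free subgroup of finite index. This subgroup does not contain $-1$, so it maps isomorphically onto a subgroup of finite index in $\rho(\Gamma)$.
\end{proof}

Let $\Delta$ be an irreducible complex Clifford module. The standard basis vectors of $\R^{p,n}$ generate a finite subgroup of the Clifford algebra, and we fix a positive definite Hermitian product $(\,\cdot\,,\cdot\,)$ on $\Delta$ invariant under it. Then vectors in $\R^p$ act by self-adjoint operators and vectors in $\R^n$ by skew-adjoint operators. The product is invariant under the preimage $K\subset\mathrm{Spin}_0(p,n)$ of $\mathrm{SO}(p)\times\mathrm{SO}(n)$.

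A homomorphism $\pi_1(M)\to\mathrm{Spin}_0(p,n)$ defines flat bundles $V$ and $S$ over $M$ with fibres $\R^{p,n}$ and $\Delta$. We call $S$ the {\sf flat spinor bundle}. An orthogonal splitting $V=V_+\oplus V_-$ into a positive and a negative definite subbundle reduces the structure group to $K$. It therefore gives a Hermitian metric on $S$ such that
\begin{equation}\label{eq:adj}
v^*=v\quad(v\in V_+),\qquad v^*=-v\quad(v\in V_-).
\end{equation}
This metric is in general not parallel for the flat connection.

\subsection{$L^2$-Betti numbers}

For a closed manifold $M$ we denote by $b_j^{(2)}(M)$ the $L^2$-Betti numbers of its universal cover. They are homotopy invariants, they are multiplied by the degree under finite covers, and their alternating sum is $\chi(M)$, see \cite{L2}. A {\sf tower} over $M$ is a sequence of covers $M_i\to M$, of degrees $d_i<\infty$, given by a decreasing chain of normal subgroups of $\pi_1(M)$ with trivial intersection.

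\begin{theorem}[\cite{BJ,J}]\label{thm:twist}
Let $M$ be a closed manifold with residually finite fundamental group, $(M_i)$ a tower over $M$, and $E$ a flat complex vector bundle over $M$, not necessarily unitary. Then, for all $j$,
\[ \lim_{i\to\infty}\frac{\dim H^j(M_i;E)}{d_i}=\operatorname{rank}E\cdot b^{(2)}_j(M). \]
\end{theorem}

This statement combines two results. Put $\Gamma=\pi_1(M)$ and let $W$ be the monodromy representation of $E^*$. With the diagonal action, the cellular complex $C_*(\tilde M)\otimes W$ consists of finitely generated free $\C\Gamma$-modules. By L\"uck approximation \cite{L1}, proved for complex coefficients in \cite{J}, the limit is the $j$-th $L^2$-Betti number of this complex. The main theorem of \cite{BJ} says that this number equals $\dim W\cdot b_j^{(2)}(M)$ whenever $\Gamma$ is sofic, in particular when it is residually finite.

\section{Vanishing of cohomology outside the middle degree}

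\subsection{A Bochner formula for the flat spinor bundle}

In this subsection $N$ is a closed $p$-manifold with a spacelike structure whose holonomy is lifted to $\mathrm{Spin}_0(p,q+1)$. We endow the flat spinor bundle $S$ with the metric given by $V_+=TN$ and $V_-=\R z\oplus\nu$.

The connection $\nabla$ preserves this splitting. It therefore induces a metric connection $\nabla$ on $S$ for which Clifford multiplication is parallel. Put
\[ b_{il}=b(e_i,e_l),\qquad Y_i=z\,e_i,\qquad Z_i=\sum_l b_{il}\,e_l , \]
where the products are Clifford products acting on $S$. By \eqref{eq:gauss}, the flat connection on $S$ is
\[ D_{e_i}=\nabla_{e_i}+\tfrac12Y_i+\tfrac12Z_i . \]
From $z^2=-1$ and \eqref{eq:adj} we obtain
\begin{equation}\label{eq:Y}
Y_i^*=Y_i,\qquad Y_iY_k+Y_kY_i=2\delta_{ik}.
\end{equation}

Let $\iota_i$ be contraction with $e_i$ and $\ve_i=\iota_i^*$ exterior multiplication by the dual covector. These operators act on the first factor of $\Lambda^*T^*N\otimes S$. They commute with $Y_k$ and $Z_k$, and $\ve_i\iota_k+\iota_k\ve_i=\delta_{ik}$. We define
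\[ A=\sum_i\ve_iY_i,\qquad B=\sum_i\ve_iZ_i,\qquad d^\nabla=\sum_i\ve_i\nabla_{e_i},\qquad P=d^\nabla+\tfrac12B . \]
These operators do not depend on the frame, and $A$ is $\nabla$-parallel. The differential of the complex computing $H^*(N;S)$ is
\begin{equation}\label{eq:dD}
d^D=P+\tfrac12A .
\end{equation}

\begin{remark}
Multiplication by $z$ is a complex structure $J$ on the bundle $S$, and $P$ is the exterior derivative of the connection $D-\frac12J(DJ)$, which preserves $J$. The same splitting of a flat connection is used for special complex manifolds \cite{ACD,CH}.
\end{remark}

\begin{lemma}\label{lem:A}
For $\alpha\in\Lambda^jT^*N\otimes S$ we have $|A\alpha|^2+|A^*\alpha|^2\geq|p-2j|\,|\alpha|^2$.
\end{lemma}

\begin{proof}
Since $A^*=\sum_k\iota_kY_k$, the equation \eqref{eq:Y} gives
\[ A^*A-AA^*=\sum_{i,k}\big((\delta_{ik}-\ve_i\iota_k)Y_kY_i-\ve_i\iota_kY_iY_k\big)=p-2\sum_i\ve_i\iota_i . \]
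Hence $|A\alpha|^2-|A^*\alpha|^2=(p-2j)|\alpha|^2$.
\end{proof}

The next lemma is the place where the sign of the normal bundle is used.

\begin{lemma}\label{lem:B}
The endomorphism $BA^*+A^*B$ is skew-adjoint.
\end{lemma}

\begin{proof}
We have
\[ BA^*+A^*B=\sum_{i,k}\ve_i\iota_k[Z_i,Y_k]+\sum_iY_iZ_i . \]
Vectors from different summands of \eqref{eq:split} anticommute. For $w\in\nu$ this gives
\[ [we_l,ze_k]=-wz\,e_le_k+zw\,e_ke_l=2\delta_{lk}\,zw, \]
so that $[Z_i,Y_k]=2z\,b_{ik}$. Since $b$ is symmetric,
\[ \sum_iY_iZ_i=-\sum_{i,l}z\,b_{il}\,e_ie_l=-\sum_iz\,b_{ii}. \]
Therefore
\begin{equation}\label{eq:cross}
BA^*+A^*B=\sum_{i,k}(\ve_i\iota_k+\ve_k\iota_i-\delta_{ik})\,z\,b_{ik}.
\end{equation}
The operator in parentheses is self-adjoint and commutes with $z\,b_{ik}$. The vectors $z$ and $b_{ik}$ are orthogonal and both lie in $V_-$. Thus \eqref{eq:adj} gives $(z\,b_{ik})^*=b_{ik}\,z=-z\,b_{ik}$, and each term of \eqref{eq:cross} is skew-adjoint.
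\end{proof}

\begin{lemma}\label{lem:d}
For every smooth $S$-valued form $\alpha$,
\[ \operatorname{Re}\int_N\big((d^\nabla A^*+A^*d^\nabla)\alpha,\alpha\big)=0, \]
where we integrate with respect to the Riemannian measure.
\end{lemma}

\begin{proof}
Since $A^*$ is parallel,
\[ d^\nabla A^*+A^*d^\nabla=\sum_i(\ve_iA^*+A^*\ve_i)\nabla_{e_i}=\sum_iY_i\nabla_{e_i}. \]
The map $X\mapsto zX$ is parallel and takes self-adjoint values. Hence the real vector field $\sum_i(Y_i\alpha,\alpha)e_i$ has divergence $2\operatorname{Re}\sum_i(Y_i\nabla_{e_i}\alpha,\alpha)$. Its integral over $N$ vanishes.
\end{proof}

\begin{theorem}\label{thm:vanishing}
Let $N$ be a closed $p$-manifold with a spacelike structure whose holonomy is lifted to $\mathrm{Spin}_0(p,q+1)$. Every smooth $j$-form $\alpha$ with values in the flat spinor bundle $S$ satisfies
\[ \|d^D\alpha\|^2+\|(d^D)^*\alpha\|^2\geq\frac{|p-2j|}{4}\,\|\alpha\|^2 . \]
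In particular $H^j(N;S)=0$ for $2j\neq p$.
\end{theorem}

\begin{proof}
By \eqref{eq:dD}, the left-hand side equals
\[ \|P\alpha\|^2+\|P^*\alpha\|^2+\tfrac14\big(\|A\alpha\|^2+\|A^*\alpha\|^2\big)+\operatorname{Re}\int_N\big((PA^*+A^*P)\alpha,\alpha\big). \]
The last term is zero by Lemmas \ref{lem:B} and \ref{lem:d}, and Lemma \ref{lem:A} gives the estimate. By the Hodge theorem for the elliptic complex $(\Omega^*(N;S),d^D)$, every cohomology class contains a form with $d^D\alpha=0$ and $(d^D)^*\alpha=0$. Such a form vanishes if $2j\neq p$.
\end{proof}

\subsection{The Singer conjecture}

We can now prove the main result.

\begin{theorem}\label{thm:singer}
Let $N$ be a closed $p$-dimensional manifold with a spacelike structure. Then
\[ b_j^{(2)}(N)=0\qquad\mbox{for } 2j\neq p . \]
If $p=2m$, then $b_m^{(2)}(N)=(-1)^m\chi(N)$.
\end{theorem}

\begin{proof}
The assertion is unchanged under finite covers. By Lemma \ref{lem:lift} we may assume that the holonomy lifts to $\mathrm{Spin}_0(p,q+1)$. By Lemma \ref{lem:graph} there is a tower $(N_i)$ over $N$. Each $N_i$ has a spacelike structure whose flat spinor bundle is the pullback of $S$. Let $2j\neq p$. Theorem \ref{thm:vanishing} gives $H^j(N_i;S)=0$ for all $i$, and Theorem \ref{thm:twist} gives $\operatorname{rank}S\cdot b_j^{(2)}(N)=0$. The last assertion follows from $\chi(N)=\sum_j(-1)^jb_j^{(2)}(N)$.
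\end{proof}

\begin{corollary}
Let $N$ be as in Theorem \ref{thm:singer}. In every tower, $b_j(N_i)/d_i\to0$ for $2j\neq p$. If $N$ is oriented and $4$ divides $p$, then $|\operatorname{sign}(N)|\leq\chi(N)$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:twist} to the trivial line bundle. For the second assertion use also $d_i\,|\operatorname{sign}(N)|=|\operatorname{sign}(N_i)|\leq b_{p/2}(N_i)$.
\end{proof}

\section{Examples}

A closed hyperbolic manifold has a spacelike structure with $q=0$. If $f_1$ and $f_2$ define spacelike structures on $N_1$ and $N_2$, then $(f_1,f_2)/\sqrt2$ defines one on $N_1\times N_2$. In this section we treat classes which contain examples that are not locally symmetric.

\subsection{Convex cocompact groups}\label{sec:cc}

A discrete subgroup $\Gamma\subset\mathrm{PO}(p,q+1)$ is {\sf $\HH^{p,q}$-convex cocompact} if it acts properly and cocompactly on a closed, properly convex subset of $\HH^{p,q}$ with non-empty interior whose ideal boundary contains no projective segment \cite{DGK1,DGK2}. Such a group is word hyperbolic.

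Suppose that its Gromov boundary is homeomorphic to $S^{p-1}$. Then, by a theorem of Seppi, Smith and Toulisse \cite{SST}, $\Gamma$ acts properly and cocompactly on a smooth spacelike submanifold $\Sigma\subset\HH^{p,q}$ diffeomorphic to $\R^p$.

\begin{corollary}\label{cor:cc}
Let $\Gamma$ be an $\HH^{p,q}$-convex cocompact group with boundary $S^{p-1}$. Then $b_j^{(2)}(\Gamma)=0$ for $2j\neq p$. Hence every closed aspherical manifold with fundamental group $\Gamma$ satisfies the Singer conjecture.
\end{corollary}

\begin{proof}
By Selberg's lemma we may assume that $\Gamma$ is torsion-free. The preimage of $\Sigma$ in $Q^{p,q}$ has two components, which are exchanged by $-1$. Every element of $\Gamma$ has a unique lift to $\mathrm O(p,q+1)$ preserving a chosen component. This defines a spacelike structure on the closed aspherical manifold $\Gamma\backslash\Sigma$, and Theorem \ref{thm:singer} applies.
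\end{proof}

The assumption on the boundary ensures that $\dim\Sigma=p$ and that the action on $\Sigma$ is cocompact. We make no claim about convex cocompact groups with a boundary of smaller dimension.

\subsection{Anti-de Sitter manifolds and branched covers}

\begin{corollary}\label{cor:ads}
Every closed spacelike hypersurface of a Lorentzian manifold of constant negative curvature and dimension at least three is aspherical and satisfies the Singer conjecture.
\end{corollary}

\begin{proof}
After scaling, the Lorentzian manifold is locally modelled on $Q^{p,1}$. Its developing map and holonomy induce a spacelike structure on the hypersurface.
\end{proof}

A globally hyperbolic spacetime has a smooth spacelike Cauchy hypersurface \cite{BS}, and all its Cauchy hypersurfaces are homeomorphic. So Corollary \ref{cor:ads} applies to every closed Cauchy hypersurface of an anti-de Sitter spacetime, and in particular to the examples of \cite{LM}.

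Next we recall the Gromov--Thurston manifolds as described in \cite[Section 2]{MST}. Let $M$ be a closed oriented hyperbolic manifold of dimension $p\geq3$ with two isometric involutions. Assume that their fixed sets are connected, null-homologous, totally geodesic hypersurfaces meeting at an angle $\pi/n$ along a connected submanifold $T$. The product of the involutions generates a cyclic group $R$ of order $n$. Let $M_k$ be the $k$-fold cyclic cover of $M/R$ branched along $T$. It is a hyperbolic cone-manifold with cone angle $2\pi k/n$. For $k=dn$ it is a $d$-fold cyclic branched cover of $M$.

\begin{corollary}\label{cor:gt}
For every $k>n$ the manifold $M_k$ satisfies the Singer conjecture. If $p=2m$, then
\[ b^{(2)}_m(M_k)=\frac kn\,|\chi(M)|+\Big(\frac kn-1\Big)|\chi(T)| . \]
\end{corollary}

\begin{proof}
By \cite[Theorem 1.1]{MST}, $M_k$ is the future boundary of the convex core of a quasifuchsian anti-de Sitter spacetime, and hence a Cauchy hypersurface. So Corollary \ref{cor:ads} applies. We have $\chi(M_k)=\frac kn(\chi(M)-\chi(T))+\chi(T)$, and the signs of $\chi(M)$ and $\chi(T)$ are $(-1)^m$ and $(-1)^{m-1}$.
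\end{proof}

\section{An application to Euler numbers of representations}

\subsection{A sharp Milnor--Wood inequality}

Let $\mathrm O^+(2m,n)\subset\mathrm O(2m,n)$ be the subgroup preserving the orientation of the maximal positive definite subspaces. Let $M$ be a closed oriented manifold of dimension $2m$ and $\sigma:\pi_1(M)\to\mathrm O^+(2m,n)$ a homomorphism. The associated flat bundle has a splitting $V=V_+\oplus V_-$, unique up to homotopy, and $V_+$ is oriented of rank $2m$. We define the {\sf Euler number} of $\sigma$ by
\[ e(\sigma)=\int_Me(V_+). \]

To estimate it we use the twisted signature theorem \cite{Lu,Me}. Let $E$ be a flat complex vector bundle over $M$ with a parallel non-degenerate Hermitian form, and let $E=E_+\oplus E_-$ be an orthogonal splitting into a positive and a negative definite subbundle. The cup product, multiplied by $\sqrt{-1}$ if $m$ is odd, is a Hermitian form on $H^m(M;E)$. Its signature satisfies
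\begin{equation}\label{eq:sign}
|\operatorname{sign}(M;E)|=2^m\Big|\int_M(\operatorname{ch}E_+-\operatorname{ch}E_-)\,\hat L(M)\Big| ,
\end{equation}
where $\hat L=1+\cdots$ is the multiplicative class of $(x/2)/\tanh(x/2)$. The use of \eqref{eq:sign} to bound characteristic numbers by Betti numbers is classical, see \cite{Gr2} and, for surfaces, \cite{KPW}. We apply it to the flat spinor bundle.

\begin{lemma}\label{lem:sign}
Suppose that $n$ is even and that $\sigma$ is lifted to $\mathrm{Spin}_0(2m,n)$. Then
\[ \operatorname{rank}S\cdot|e(\sigma)|\leq\dim H^m(M;S). \]
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_{2m}$ be the standard basis of $\R^{2m}$. The element $\omega=(\sqrt{-1})^me_1\cdots e_{2m}$ is a self-adjoint involution of $\Delta$. Let $v,w$ be distinct standard basis vectors of $\R^{2m,n}$. If both are positive or both are negative, then $vw$ is skew-adjoint and commutes with $\omega$. Otherwise $vw$ is self-adjoint and anticommutes with $\omega$. Hence the Hermitian form $(\omega\,\cdot\,,\cdot\,)$ is invariant under $\mathrm{Spin}_0(2m,n)$. It defines a parallel form on $S$, and the eigenbundles $S_\pm$ of $\omega$ are definite.

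As a representation of $K$, the module $\Delta$ is the tensor product of the spin representations of $\mathrm{Spin}(2m)$ and $\mathrm{Spin}(n)$, and $\omega$ is the chirality operator of the first factor. Let $\pm x_a$ and $\pm y_c$ be the Chern roots of the complexifications of $V_+$ and $V_-$. Since $\dim M=2m$,
\[ \operatorname{ch}S_+-\operatorname{ch}S_-=\pm\prod_{a=1}^m(e^{x_a/2}-e^{-x_a/2})\prod_{c=1}^{n/2}(e^{y_c/2}+e^{-y_c/2})=\pm2^{n/2}e(V_+). \]
As $\operatorname{rank}S=2^{m+n/2}$, the equation \eqref{eq:sign} gives $|\operatorname{sign}(M;S)|=\operatorname{rank}S\cdot|e(\sigma)|$. The signature of a Hermitian form is bounded by its dimension.
\end{proof}

\begin{theorem}\label{thm:mw}
Let $M$ be a closed oriented $2m$-manifold with residually finite fundamental group. For every $n$ and every homomorphism $\sigma:\pi_1(M)\to\mathrm O^+(2m,n)$,
\[ |e(\sigma)|\leq b_m^{(2)}(M). \]
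\end{theorem}

\begin{proof}
Adding a trivial negative line does not change $e(\sigma)$, so we may take $n$ even. Both sides are multiplied by the degree under finite covers. By Lemma \ref{lem:lift} we may therefore assume that $\sigma$ lifts to the spin group. In a tower, Lemma \ref{lem:sign} gives
\[ \operatorname{rank}S\cdot d_i\,|e(\sigma)|\leq\dim H^m(M_i;S). \]
We divide by $d_i$ and apply Theorem \ref{thm:twist}.
\end{proof}

\begin{corollary}\label{cor:mw}
Let $M$ be a closed oriented $2m$-manifold with a spacelike structure, for example a hyperbolic manifold. Every homomorphism $\sigma:\pi_1(M)\to\mathrm O^+(2m,n)$ satisfies
\[ |e(\sigma)|\leq|\chi(M)| . \]
Equality holds for the holonomy of any spacelike structure on $M$.
\end{corollary}

\begin{proof}
The inequality follows from Lemma \ref{lem:graph} and Theorems \ref{thm:singer} and \ref{thm:mw}. For the holonomy of a spacelike structure we have $V_+=TM$ by \eqref{eq:split}.
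\end{proof}

For $m=1$ this is the Milnor--Wood inequality for $\mathrm{SO}_0(2,n)$, see \cite{BIW}. For $n=1$ and hyperbolic $M$ it is the inequality for the volume of a representation, see \cite{Go}. We also obtain an analogue of Kneser's inequality for maps between surfaces.

\begin{corollary}
Let $M$ and $N$ be closed oriented $2m$-manifolds with spacelike structures. Every continuous map $\phi:M\to N$ satisfies $|\deg\phi|\,|\chi(N)|\leq|\chi(M)|$.
\end{corollary}

\begin{proof}
If $\rho$ is the holonomy of $N$, then $|e(\rho\circ\phi_*)|=|\deg\phi|\,|\chi(N)|$.
\end{proof}

\subsection{The case of equality for Anosov representations}

We use the following result of \cite{DGK1,DGK2}. Let $\Gamma$ be a word hyperbolic group with connected boundary and $\sigma:\Gamma\to\mathrm O(p,n)$ a representation that is Anosov with respect to the stabilizer $P_1$ of an isotropic line. Then either the image of $\sigma$ is $\HH^{p,n-1}$-convex cocompact, or it is $\HH^{n,p-1}$-convex cocompact for the opposite quadratic form.

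\begin{proposition}\label{prop:anosov}
Let $M$ be a closed oriented aspherical $2m$-manifold whose fundamental group is word hyperbolic with boundary $S^{2m-1}$. Let $\sigma:\pi_1(M)\to\mathrm O^+(2m,n)$ be $P_1$-Anosov. Then $|e(\sigma)|=|\chi(M)|$ if $\sigma$ is $\HH^{2m,n-1}$-convex cocompact, and $e(\sigma)=0$ otherwise.
\end{proposition}

\begin{proof}
The projectivization of $\sigma$ has finite kernel, so it is injective because $\pi_1(M)$ is torsion-free.

In the first case, the proof of Corollary \ref{cor:cc} gives a closed aspherical manifold $N$ with $\pi_1(N)=\pi_1(M)$ and with a spacelike structure. Its holonomy agrees with $\sigma$ on a subgroup of index at most two. The corresponding covers of $M$ and $N$ are homotopy equivalent, so Corollary \ref{cor:mw} gives $|e(\sigma)|=|\chi(M)|$.

In the second case, $\sigma$ preserves a non-empty properly convex set of positive lines. This set is contractible, so $V$ has a positive line subbundle. We may choose $V_+$ to contain it. On a cover of degree at most two, $V_+$ then has a nowhere vanishing section, and hence $e(\sigma)=0$.
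\end{proof}

\begin{remark}
For a closed hyperbolic $2m$-manifold, the $P_1$-Anosov representations attaining equality in Corollary \ref{cor:mw} are thus exactly the $\HH^{2m,n-1}$-convex cocompact ones. For $m=1$ the Anosov assumption is known to be unnecessary \cite{BIW,CTT}. We do not know whether it can be removed when $m\geq2$ and $n\geq2$.
\end{remark}

\end{document}
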